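\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TL}{\widetilde{O}}
\newcommand{\HO}{\widehat{O}}
\newcommand{\SDO}{\textsc{Sdo}}
\newcommand{\DO}{\textsc{Do}}
\newcommand{\SSR}{\textsc{Ssrp}}
\newcommand{\QU}{\textsc{Query}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\entry}{entry}

\title{Fault Tolerant Distance Oracles and Single Source Replacement Paths\\ in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an undirected unweighted graph with a source $s$, we build an oracle of size $O(n\sqrt n)$ that reports in $\TL(1)$ time the distance from $s$ to any vertex after one edge or one vertex fails. The construction is deterministic and takes $O(n^{\omega(1/2)+\eps})$ time, where $\omega(1/2)$ is the exponent of multiplying a $\sqrt n\times n$ matrix by an $n\times n$ matrix. This exponent is below $2.043$, and it equals $2$ by a recent preprint of Uzna\'nski. The earlier bounds were $\TL(m\sqrt n)$, by Dey and Gupta (ESA 2022), and $\TL(n^\omega)$, by Bil\`o et al.\ (ESA 2021). Any such oracle computes a Boolean matrix product of the same shape. We solve the single source replacement path problem within the same time.

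We also build an all-pairs oracle with constant query time in deterministic $O(Mn^{\omega+\eps})$ time, for undirected graphs with integer weights in $[1,M]$. This matches the best bound for computing the distances without any fault, and it answers a question of Gu and Ren (ICALP 2021).
\end{abstract}

\section{Introduction}

When a link or a node of a network goes down, we would like to know the new distances without recomputing them. This paper asks how quickly one can prepare for every possible single failure.

Throughout, $G=(V,E)$ is a simple connected undirected graph with $n$ vertices, $m$ edges and integer weights in $[1,M]$, where $M\le n$. The unweighted case is $M=1$. A \emph{fault} is an edge or a vertex.

\begin{definition}
A \emph{fault tolerant distance oracle} answers $\QU(s,t,z)$: return the distance $d(s,t,z)$ from $s$ to $t$ in $G-z$, where $z\ne s,t$ is a fault. As in \cite{DG22}, the oracle is an $\SDO(1)$ if $s$ is fixed in advance, and a $\DO(1)$ otherwise.
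\end{definition}

Let $\omega(a)$ be the exponent of multiplying an $n^a\times n$ matrix by an $n\times n$ matrix, and let $\omega=\omega(1)$. It is known that $\omega<2.372$ and $\omega(1/2)<2.043$ \cite{ADVXXZ25}. Recent preprints give $\omega\le 9/4$ \cite{OpenAI26} and $\omega(1/2)=2$ \cite{Uzn26}. Our proofs do not depend on these values. Below, $\eps>0$ is an arbitrarily small constant.

For edge faults in unweighted graphs, Gupta and Singh \cite{GS18} gave an $\SDO(1)$ with size\footnote{$\TL(\cdot)$ hides polylogarithmic factors and $\HO(\cdot)$ hides $n^{o(1)}$ factors.} $\TL(n\sqrt n)$ and query time $\TL(1)$. Bil\`o et al.\ \cite{BCFS21} showed that this size is nearly optimal. They built such an oracle in $\TL(m\sqrt n+n^2)$ time, and in $\TL(Mn^\omega)$ time using fast matrix multiplication. Dey and Gupta \cite{DG22} brought the first bound down to $\TL(m\sqrt n)$, which is conditionally optimal among combinatorial algorithms. So the best known construction time is $\TL(\min\{m\sqrt n,n^\omega\})$. Our main result replaces $\omega$ by $\omega(1/2)$.

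\begin{theorem}\label{thm:sdo}
For undirected unweighted graphs, an $\SDO(1)$ for edge and vertex faults, with size $O(n\sqrt n)$ and query time $\TL(1)$, can be built deterministically in $O(n^{\omega(1/2)+\eps})$ time. More generally, if $M\le n^\mu$ for a constant $\mu\in[0,1]$, the size is $O(n\sqrt{Mn})$ and the construction time is $O(Mn^{\omega((1+\mu)/2)+\eps})$.
\end{theorem}

With $\omega(1/2)=2$, the time for unweighted graphs is $O(n^{2+\eps})$. This is almost linear for dense graphs, and it is polynomially smaller than $m\sqrt n$ whenever $m\ge n^{3/2+\Omega(1)}$. Whatever the value of $\omega(1/2)$, the shape of the product cannot be improved. The next lemma is essentially the reduction of Chechik and Cohen \cite{CC19}; we recall its proof in Appendix~\ref{app:lower}.

\begin{lemma}\label{lem:lower}
The Boolean product of a $\lceil\sqrt n\rceil\times n$ matrix and an $n\times n$ matrix can be read off $O(n\sqrt n)$ queries to one $\SDO(1)$ on an unweighted graph with $O(n)$ vertices.
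\end{lemma}

For $M=1$, every product used for Theorem~\ref{thm:sdo} is Boolean. Hence building the oracle and computing this Boolean product have the same deterministic exponent.

Next consider arbitrary sources. Demetrescu et al.\ \cite{DTCR08} gave a $\DO(1)$ with size $\TL(n^2)$ and constant query time, and Bernstein and Karger \cite{BK09} built one in $\TL(mn)$ time. The fastest algebraic constructions are randomized, with stated times $O(Mn^{2.5794})$ \cite{GR21} and, for unweighted graphs, $O(n^{2.529})$ \cite{KS23}. Both also handle directed graphs, and neither drops below $n^{2.5}$ even if $\omega=2$. In contrast, the fault-free distances of an undirected graph take only $\TL(Mn^\omega)$ time \cite{SZ99}. Gu and Ren \cite{GR21} asked whether this time suffices for a $\DO(1)$ in undirected graphs. It does, up to the $\eps$ inherent in the definition of $\omega$.

\begin{theorem}\label{thm:do}
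For undirected graphs with integer weights in $[1,M]$, a $\DO(1)$ for edge and vertex faults, with size $\TL(n^2)$ and query time $O(1)$, can be built deterministically in $O(Mn^{\omega+\eps})$ time.
\end{theorem}

Three questions remain open. We do not improve on \cite{DG22} for $m\le n^{3/2}$, although the fault-free problem with $\sqrt n$ sources has just been solved in slightly subquadratic time in that range \cite{Sub26}. For $n^\tau$ sources one would expect an oracle with construction exponent $\omega((1+\tau)/2)$; we prove this only for $\tau=0$ and $\tau=1$. Finally, we have no matching lower bound for the dependence on $M$.

\subsection{Application: Replacement Path Problems}

\begin{definition}[$\SSR$ problem]
Given a source $s$, output a shortest path tree from $s$, together with $d(s,t,z)$ for every vertex $t$ and every fault $z\neq s,t$ on the tree path to $t$.
\end{definition}

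The best known bounds are $\TL(m\sqrt n+n^2)$ for unweighted graphs \cite{CC19}, where \cite{DG22} replaces $n^2$ by the output size, and $\TL(Mn^\omega)$ \cite{GV20,BCFS21}.

\begin{theorem}\label{thm:ssrp}
If $M\le n^\mu$, the $\SSR$ problem can be solved deterministically in $O(Mn^{\omega((1+\mu)/2)+\eps})$ time.
\end{theorem}

The output can have $\Theta(n^2)$ entries. So with $\omega(1/2)=2$, the exponent for unweighted graphs is optimal unconditionally. Theorem~\ref{thm:sdo} follows from Theorem~\ref{thm:ssrp} and the following compression result.

\begin{lemma}[{\cite[Theorem 2]{BCFS21}}]
From the output of the $\SSR$ problem, for edge faults or for vertex faults, an $\SDO(1)$ with size $O(n\sqrt{Mn})$ and query time $\TL(1)$ can be built deterministically in $O(n^2)$ time.
\end{lemma}

The \emph{dual fault replacement path problem} asks for the distance between two fixed vertices after each pair of edge faults. Nogler and Vassilevska Williams \cite{NV26} show that in undirected graphs an $O(n^c)$ time $\SSR$ algorithm, with $c\ge2$, yields an $\TL(n^c)$ time algorithm for this problem on the same set of weights. We thus improve their $\TL(n^\omega)$ bound.

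\begin{corollary}
In undirected unweighted graphs, the dual fault replacement path problem can be solved in $O(n^{\omega(1/2)+\eps})$ time.
\end{corollary}

\subsection{Related Work}

Saha, Xu and Ye \cite{SXY26} compute the distances from $n^a$ sources of an undirected unweighted graph in $n^{\omega(a)+o(1)}$ time. Their theorem is the fault-free unweighted case of our Lemma~\ref{lem:search}, and that case is not new. We need a version in which each search deletes its own large set of vertices.

Section~\ref{sec:sdo} follows the division into near and far faults of Chechik and Cohen \cite{CC19}. It uses landmarks at many scales as in Gupta, Jain and Modi \cite{GJM20}, and it evaluates the landmark recurrences by Dijkstra's algorithm as in Harada and Izumi \cite{HI26}. We replace their random landmarks by separators found by ball growing \cite{Awe85}.

In Section~\ref{sec:do}, handling all faults of one depth together comes from \cite{DTCR08}. The landmark tables, and the idea of storing one value for a whole interval of faults, come from \cite{BK09}. The hitting set computation is King's \cite{King99}, and heavy paths are due to Sleator and Tarjan \cite{ST83}.

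\section{Preliminaries}

We write $w(uv)$ for the weight of an edge, $d(u,v)$ for distance in $G$, $|P|$ for the length of a walk $P$, and $P[u,v]$ for a subpath. When the source $s$ is fixed, $D(v)=d(s,v)$ and $T$ is a shortest path tree from $s$. The subtree rooted at $v$ is $T_v$, and $e_v$ is the edge from $v$ to its parent. The \emph{depth} of $v$ counts the edges of its tree path. A fault $z$ \emph{affects} $t$ if it lies on the tree path to $t$; otherwise $d(s,t,z)=D(t)$. A \emph{replacement path} is any shortest $s$--$t$ path in $G-z$. Logarithms are to base $2$.

\begin{lemma}\label{lem:subtree}
If $u,t\in T_c$, then no shortest $u$--$t$ path contains a proper ancestor $y$ of $c$.
\end{lemma}
\begin{proof}
We have $d(u,y)+d(y,t)=D(u)+D(t)-2D(y)>D(u)+D(t)-2D(c)\ge d(u,t)$.
\end{proof}

In a graph $H$, let $n_H$ be the number of vertices, and let $\vol(X)$ be the sum of the degrees of the vertices in $X$. We say $H$ is a \emph{$\phi$-expander} if at least $\phi\vol(X)$ edges leave every set $X$ that has at most half of the total volume. Any two vertices of a $\phi$-expander are joined by a path of $O(\phi^{-1}\log n)$ edges. We use three known tools, all deterministic.

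\begin{lemma}[\cite{CGLNPS20}]\label{lem:expander}
In $m^{1+o(1)}$ time, the vertices of a graph with $m$ edges can be partitioned so that each part induces an $m^{-o(1)}$-expander and at most half of the edges join different parts.
\end{lemma}

\begin{lemma}[\cite{AGM97,AN96,Zwi02}]\label{lem:product}
The $(\min,+)$-product of a $\lceil k^a\rceil\times k$ matrix and a $k\times k$ matrix, with entries in $\{0,\dots,W\}\cup\{\infty\}$, can be computed in $\TL(Wk^{\omega(a)+\eps})$ time. For $a=1$, the same time suffices to find a \emph{witness}, that is, an index attaining the minimum, for every finite entry.
\end{lemma}

\begin{lemma}[\cite{BF00}]\label{lem:lca}
After linear preprocessing time, least common ancestor queries in a tree and range minimum queries in an array take $O(1)$ time.
\end{lemma}

\section{Overview of our algorithm}

Both oracles are assembled from one kind of shortest path computation.

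\begin{definition}[Search]\label{def:search}
A \emph{search} has a source $s$, whose distances $D(\cdot)$ are given, and pairwise disjoint \emph{regions} $R\subseteq V$. Each region has a \emph{spine} $Q_R$. This is a shortest path of $G$, possibly empty, which need not lie inside $R$. Each $v\in R$ has a \emph{seed} $\sigma(v)\ge D(v)$, which is a polynomially bounded integer or $\infty$. Seeds are $\infty$ on $R\cap Q_R$, and wherever we do not specify them.

An \emph{$R$-walk} to $t\in R$ is a walk $v_0,\dots,v_k=t$, with $k\ge0$, that uses no edge of $Q_R$ and has $v_1,\dots,v_{k-1}\in R\setminus Q_R$. Its \emph{cost} is its length plus $\sigma(v_0)$ if $v_0\in R$, and its length plus $D(v_0)$ if $v_0\notin R$. For every region $R$ and every $t\in R$, the search returns the least cost $\lambda(t)$ of an $R$-walk to $t$.
\end{definition}

Note that $\lambda(t)\ge D(t)$. The main technical result of the paper is that many searches together cost about one matrix product.

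\begin{lemma}\label{lem:search}
For a constant $a\in[0,1]$, any $\HO(n^a)$ searches can be carried out deterministically in $O(Mn^{\omega(a)+\eps})$ time.
\end{lemma}

To prove it, we split the edges into expanders. A spine is a shortest path, so it has few vertices in each expander. A search may block many spines, but each vertex is cut off from only one of them. Expansion then forces almost all values $\lambda(t)$ in an expander into a short interval, so the search needs few matrix--vector products there. Different searches reach an expander at different times. We let them wait until enough of them are ready to share one product.

Section~\ref{sec:sdo} solves the $\SSR$ problem with $\TL(\sqrt{Mn})$ searches, and Section~\ref{sec:do} builds a $\DO(1)$ with $\TL(n)$ searches. Both need only $\TL(Mn^2)$ further time, apart from three products in Section~\ref{sec:do}.

\section{Running many searches together}\label{sec:search}

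\subsection{Splitting the graph into pieces}

Group the edges by weight into the classes $[W,2W)$, for $W=1,2,4,\dots$. In each class, apply Lemma~\ref{lem:expander}, remove the edges that lie inside parts, and repeat on the remaining edges. In $n^{2+o(1)}$ time this partitions $E$ into subgraphs, which we call \emph{pieces}. Each piece $H$ is a $\phi$-expander with $\phi=n^{-o(1)}$, and its weights lie in one class $[W,2W)$. Each vertex is in $O(\log^2n)$ pieces, so $N=\sum_H n_H$ satisfies $n\le N=\TL(n)$.

Fix $\Lambda=\Theta(\phi^{-1}\log n)=n^{o(1)}$ such that any two vertices of a piece are joined by a path of at most $\Lambda$ edges. Their distance is then at most $2W\Lambda$. Hence a shortest path of $G$ has at most $f=2W\Lambda+1$ vertices in $H$. Put $\theta=2fn_H/\phi=\HO(Mn_H)$. The numbers $W$, $f$ and $\theta$ depend on the piece, and volumes are measured inside it.

\begin{lemma}\label{lem:concentration}
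Let $\lambda:V(H)\to\mathbb Z\cup\{\infty\}$. Suppose every $t$ has at most $f$ neighbours $u$ in $H$ with $\lambda(t)>\lambda(u)+2W$. Then there is an interval $I$ of length $O(W\Lambda)$ such that the vertices with a finite value outside $I$ have total volume at most $2\theta$.
\end{lemma}
\begin{proof}
Call an edge $ut$ \emph{bad} if $\lambda(t)>\lambda(u)+2W$ for one of its two orientations. There are at most $fn_H=\phi\theta/2$ bad edges. Let $\nu$ be a median, so that each of $\{\lambda<\nu\}$ and $\{\lambda>\nu\}$ has at most half of the volume. If $\nu=\infty$, all edges leaving $\{\lambda<\infty\}$ are bad. This set then has volume at most $\theta$, and we are done.

Otherwise let $X_k=\{\lambda>\nu+2kW\}$. An edge leaving $X_{k+1}$ is bad unless it ends in $X_k\setminus X_{k+1}$. Therefore
\[
\phi\vol(X_{k+1})\le \vol(X_k)-\vol(X_{k+1})+\phi\theta/2 .
\]
As long as $\vol(X_{k+1})>\theta$, this gives $\vol(X_k)\ge(1+\phi/2)\vol(X_{k+1})$. So $\vol(X_k)\le\theta$ for some $k=O(\Lambda)$. The same argument applies to the sets $\{\lambda<\nu-2kW\}$.
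\end{proof}

\subsection{One search}

A \emph{window} of $H$ is an interval $[jW,(j+1)W)$. A \emph{request} to $H$ consists of a set $X\subseteq V(H)$ with integer labels $\ell(u)$ that lie in one window. Its answer gives, for every $t\in V(H)$, the minimum of $\ell(u)+w(ut)$ over the edges $ut$ of $H$ with $u\in X$. After subtracting $jW$ from the labels, this is the $(\min,+)$-product of a vector with the weight matrix of $H$, and all finite entries are below $2W$.

\begin{lemma}\label{lem:one}
A search can be carried out with $n^{o(1)}$ requests to each piece and $\HO(Mn)$ further time.
\end{lemma}
\begin{proof}
There are three steps.

\medskip\noindent\emph{Step 1: entering a region.} For each region $R$ and each $t\in R$ we compute
\[
\entry(t)=\min\{D(u)+w(ut): u\notin R,\ ut\in E\setminus E(Q_R)\}.
\]
Number the regions from $1$, and give region number $0$ to the vertices in no region. A \emph{mask} prescribes one bit of the region number and at most two bits of the vertex name, and it selects the vertices that agree with it. There are $O(\log^3n)$ masks. A mask is \emph{safe} for $t$ if its region bit differs from that of $t$ and it selects neither of the at most two neighbours of $t$ along $Q_R$. A safe mask selects only neighbours $u$ allowed in the minimum. Conversely, each allowed $u$ is selected by some safe mask: prescribe bits in which $u$ differs from $R$ and from these two neighbours.

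The values of $D$ on $H$ meet $O(\Lambda)$ windows. For each such window and each mask, we make a request with the selected vertices $u$ whose label $D(u)$ is in the window. Then $\entry(t)$ is the least answer for $t$, over all pieces and all masks that are safe for $t$.

\medskip\noindent\emph{Step 2: vertices off the spines.} Let $U$ be the union of the sets $R\setminus Q_R$. We run Dijkstra's algorithm in $G[U]$ with initial labels $\min\{\sigma(t),\entry(t)\}$. An edge $ut$ between different regions never improves the label of $t$. Indeed, the label of $u$ is at least $D(u)$, and $ut$ is not on the spine of $t$'s region because $t$ is not. So the final labels are the values $\lambda(t)$.

We delay the relaxations. Let $X$ be the set of vertices of $H$ settled with a label in the window $[jW,(j+1)W)$. If $X$ is nonempty, we relax all edges of $H$ out of $X$ at time $(j+1)W$, before any label of that size or more is settled. These edges weigh at least $W$, so the delay does not change the result. We scan the edges if $\vol(X)\le2\theta$, and we make one request otherwise.

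To bound the cost, put $\lambda(v)=D(v)$ for the vertices in no region. Let $ut$ be an edge of $H$. We claim that $\lambda(t)\le\lambda(u)+w(ut)$, unless $t$ is in a region $R$ and $u\in Q_R$. If $t$ is in no region, then $\lambda(t)=D(t)\le D(u)+w(ut)$. If $t\in R$ and $u\notin R\cup Q_R$, then $u,t$ is an $R$-walk of cost $D(u)+w(ut)$. In both cases the claim follows from $D(u)\le\lambda(u)$. If $t\in R$ and $u\in R\setminus Q_R$, we extend the best $R$-walk to $u$ by the edge $ut$.

Since $Q_R$ has at most $f$ vertices in $H$, Lemma~\ref{lem:concentration} applies. The windows that miss $I$ cause no request, and scanning all of them costs $O(\theta)$. Each of the other $O(\Lambda)$ windows costs one request or a scan of $O(\theta)$ edges.

\medskip\noindent\emph{Step 3: vertices on the spines.} For $t\in R\cap Q_R$, the value $\lambda(t)$ is the minimum of $\entry(t)$ and of $\lambda(u)+w(ut)$ over the neighbours $u\in R\setminus Q_R$. In each piece $H$ we look up all such pairs $(t,u)$ in the adjacency matrix. Each $u$ is paired with at most $f$ vertices $t$, so this takes $\TL(fn_H)$ time.

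Including heap operations, the three steps spend $\HO(Mn_H)$ time on $H$. The sum over all pieces is $\HO(Mn)$.
\end{proof}

\subsection{Sharing the requests}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
By splitting the searches into $n^{o(1)}$ groups, we may assume that there are at most $n^a$ of them. Each makes at most $r=n^{o(1)}$ requests to each piece. We run every search until it finishes or needs the answer to a request. In the latter case it waits at the corresponding piece.

We work in $O(\log n)$ phases. A phase starts with $K$ unfinished searches and ends when at most $K/2$ remain. During the phase more than $K/2$ searches are waiting, so some piece $H$ has at least
\[
k_H=\lceil Kn_H/(2N)\rceil
\]
of them. We keep a list of such pieces. We take one, answer exactly $k_H$ of its requests by one $(\min,+)$-product, and resume those searches.

Since $K/N\le n^{a-1}\le n_H^{a-1}$, we have $k_H\le\lceil n_H^a\rceil$. By Lemma~\ref{lem:product}, the product takes $\TL(Mn_H^{\omega(a)+\eps})$ time. During the phase $H$ receives at most $rK$ requests, so it needs at most $2rN/n_H$ products. As $\omega(a)\ge2$, the products of a phase cost
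\[
\TL\Big(\sum_H \frac{rN}{n_H}\,Mn_H^{\omega(a)+\eps}\Big)
\le\TL\big(rN^2Mn^{\omega(a)-2+\eps}\big)=\HO(Mn^{\omega(a)+\eps}).
\]
The remaining work is $\HO(Mn^{1+a})$ by Lemma~\ref{lem:one}, plus $n^{2+o(1)}$ for finding the pieces. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Two uses of a search}

One search finds the distances from any vertex $l$. Take the single region $V$, an empty spine and the seed $\sigma(l)=D(l)$. Then $\lambda(t)=D(l)+d(l,t)$. One search also handles many faults at once.

\begin{lemma}\label{lem:faults}
Let $0\le\Delta\le\infty$ and $R_v=\{t\in T_v: D(t)\le D(v)+\Delta\}$. Let $A\subseteq V\setminus\{s\}$ be such that the sets $R_v$, $v\in A$, are disjoint. Then one search determines, for all $v\in A$, $z\in\{v,e_v\}$ and $t\in T_v$, whether $d(s,t,z)\le D(v)+\Delta$, and if so its value.
\end{lemma}
\begin{proof}
Use the regions $R_v$, with the single edge $e_v$ as the spine of $R_v$. First let $\Delta=\infty$. We claim that
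\[
d(s,t,v)=\lambda(t)\quad(t\ne v),\qquad d(s,t,e_v)=\min\{\lambda(t),\ \lambda(v)+D(t)-D(v)\}.
\]
An $R_v$-walk of finite cost starts outside $T_v$. Preceded by the tree path to its start, it avoids $e_v$, and it contains $v$ only if it ends there. So the right sides are upper bounds. Conversely, consider a replacement path from its last vertex outside $T_v$ onwards. If this part avoids $v$, it is an $R_v$-walk. Otherwise the fault is $e_v$. Then the portion up to $v$ is an $R_v$-walk, and the rest has length at least $D(t)-D(v)$. This proves the claim.

Now let $\Delta$ be finite. A path from $s$ of length at most $D(v)+\Delta$, or an $R_v$-walk of at most that cost, visits only vertices $u$ with $D(u)\le D(v)+\Delta$. For these vertices, being in $R_v$ is the same as being in $T_v$. So each formula holds as soon as one of its sides is at most $D(v)+\Delta$. For $t\notin R_v$, already $D(t)$ exceeds this bound.
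\end{proof}

\section{Algorithm to build SDO(1)}\label{sec:sdo}

This section proves Theorem~\ref{thm:ssrp}. Compute $T$ and $D$, and put $\rho=\lceil\sqrt{Mn}\rceil\ge M$.

We only need to consider a fault $z$ that is a tree edge, or a vertex other than $s$ that has a child. We attach a vertex $c$ and a set $Y_z$ to it.
\begin{itemize}
\item If $z=e_v$, let $c=v$ and $Y_z=\emptyset$.
\item If $z$ is a vertex, let $c$ be a child of $z$ with the largest subtree, and let $Y_z=T_z\setminus(T_c\cup\{z\})$.
\end{itemize}
Let $c'$ be the parent of $c$, so that $z$ is $c'$ or the edge $c'c$. The targets affected by $z$ are those of $T_c\cup Y_z$. For $t\in T_c$ put $\gap(t)=D(t)-D(c')=d(c',t)$. If $t\in Y_z$, then $T_z$ is at least twice as large as the child subtree containing $t$. Hence each vertex lies in at most $\log n$ of the sets $Y_z$.

\subsection{Short answers, and faults with a large set $Y_z$}

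Call the value $d(s,t,z)$ \emph{short} if it is at most $D(c')+22\rho$. Put $\Delta=22\rho$, and group the vertices $v\ne s$ by the residue of $D(v)$ modulo $\Delta+1$. Within a group, the sets $R_v$ of Lemma~\ref{lem:faults} are disjoint. So $O(\rho)$ searches find all short values.

Call $z$ \emph{big} if $|Y_z|\ge\rho/M$. There are at most $Mn\log n/\rho=\TL(\rho)$ big faults. We spend one search with $\Delta=\infty$ on each of them.

\subsection{Landmarks}

\begin{lemma}\label{lem:separator}
For any $h\ge1$, we can find in $\TL(m)$ time a set $L_h$ of at most $4Mn\log n/h$ vertices that meets every path whose ends are at distance more than $h$.
\end{lemma}
\begin{proof}
Let $\xi=4M\log n/h$. If $\xi\ge1$, take $L_h=V$. Otherwise repeat the following until no vertex is left. Pick a vertex, and let $B_r$ be the ball of radius $rM$ around it in the remaining graph. Take the least $r$ with $|B_{r+1}|\le(1+\xi)|B_r|$. Add $B_{r+1}\setminus B_r$ to $L_h$, and delete $B_{r+1}$.

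Clearly $|L_h|\le\xi n$. Also $2^{\xi r}\le(1+\xi)^r\le n$, so $rM\le h/4$. Every remaining neighbour of $B_r$ is in $B_{r+1}$. So each component of $G-L_h$ lies inside one of the sets $B_r$, and its vertices are at distance at most $h/2$ from each other. Each ball is grown by Dijkstra's algorithm, which scans only edges that are then deleted.
\end{proof}

We compute $L_h$ for the \emph{scales} $h=\rho,2\rho,4\rho,\dots$ up to $Mn$. These sets contain $\TL(Mn/\rho)=\TL(\rho)$ \emph{landmarks} in total. With one search per landmark, we get the distances from all of them.

\subsection{The remaining answers}

Fix a fault $z$ that is not big. For $t\in T_c$, let $h(t)=\rho$ if $\gap(t)<4\rho$. Otherwise let $h(t)$ be the largest scale that is at most $\gap(t)/4$. In both cases $h(t)>\gap(t)/8$.

Call a vertex $l\ne t$ \emph{eligible} for $t$ if $l\in T_c$ or $d(l,t)<\gap(t)$. Every shortest path from an eligible $l$ to $t$ avoids $c'$, and hence avoids $z$. This follows from Lemma~\ref{lem:subtree} in the first case, and from $\gap(t)=d(c',t)$ in the second.

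\begin{lemma}\label{lem:hit}
Let $t\in T_c$, and suppose $d(s,t,z)$ is finite and not short. Then every replacement path $P$ to $t$ contains a vertex of $L_{h(t)}$ that is eligible for $t$.
\end{lemma}
\begin{proof}
There are two cases.
\begin{enumerate}
\item $\gap(t)\ge4\rho$.

Write $h=h(t)$, so that $M\le h\le\gap(t)/4$. Let $t'$ be the vertex before $t$ on $P$. Let $u$ be the last vertex of $P$ with $d(u,t)>2h$; it exists because $d(s,t)\ge4h$. Then $u$ precedes $t'$ and $d(u,t')>h$, so $P[u,t']$ meets $L_h$. Every vertex of $P[u,t']$ is within distance $2h+M<\gap(t)$ of $t$, so it is eligible.

\item $\gap(t)<4\rho$.

Let $u$ be the last unaffected vertex of $P$, so that $|P[s,u]|=D(u)$. Let $y$ be the first vertex of $T_c$ after $u$. The vertices between $u$ and $y$ lie in $Y_z$, so $|P[u,y]|\le(|Y_z|+1)M\le2\rho$. By Lemma~\ref{lem:subtree}, $P[y,t]$ is a shortest path of $G$. Call its length $\ell$. Since $G$ is undirected, $D(u)\le D(t)+\ell+2\rho$. Therefore
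\[
D(c')+22\rho<|P|\le D(u)+2\rho+\ell<D(c')+8\rho+2\ell,
\]
which gives $\ell>7\rho$.

Each vertex of $Y_z$ is within distance $|Y_z|M<\rho$ of $z$. So the vertices of $Y_z$ on $P[y,t]$, if any, span a subpath of length less than $2\rho$. Delete this subpath and the vertex $t$ from $P[y,t]$. What remains is at most two shortest paths inside $T_c$, of total length more than $7\rho-2\rho-3M\ge2\rho$. One of them is longer than $\rho$, so it meets $L_\rho$. All its vertices are eligible.\qedhere
\end{enumerate}
\end{proof}

We now run Dijkstra's algorithm on an auxiliary digraph $G_z$ with the vertices of $G-z$. An unaffected vertex $t$ has initial label $D(t)$, and a vertex with a short value has that value as its initial label. All other initial labels are $\infty$. There are two kinds of arcs.
\begin{itemize}
\item For $t\in Y_z$ and each neighbour $u\ne z$ of $t$, there is an arc $u\to t$ of weight $w(ut)$.
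\item For $t\in T_c$ and each eligible $l\in L_{h(t)}$, there is an arc $l\to t$ of weight $d(l,t)$.
\end{itemize}

\begin{lemma}
The final label of every vertex $t$ of $G_z$ is $d(s,t,z)$.
\end{lemma}
\begin{proof}
Each finite initial label and each arc stands for a path that avoids $z$, so no label is too small. For the other direction, use induction on the finite value $d(s,t,z)$. We may assume that $t$ is affected and that its value is not short. Let $P$ be a replacement path. If $t\in Y_z$, the last edge of $P$ is an arc. If $t\in T_c$, Lemma~\ref{lem:hit} gives an arc $l\to t$ with $l$ on $P$, and its weight is at most $|P[l,t]|$. In both cases the tail of the arc has a smaller value, so its label is correct. Hence the label of $t$ is at most $|P|$.
\end{proof}

\subsection{Construction time}

There are $O(n)$ digraphs $G_z$, each with at most $n$ vertices. Together they have $O(m\log n)$ arcs of the first kind. For the second kind, fix $t$. Each proper ancestor $c'$ of $t$ gives at most two faults with $t\in T_c$. For each of them we examine $|L_{h(t)}|=\TL(Mn/\gap(t))$ landmarks. Different ancestors have different gaps, and the gaps are integers in $[1,Mn]$. So the sum for $t$ is harmonic and equals $\TL(Mn)$. Building all the digraphs and running Dijkstra's algorithm on them thus takes $\TL(Mn^2)$ time.

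We used $\TL(\rho)=\TL(n^{(1+\mu)/2})$ searches. Lemma~\ref{lem:search} now proves Theorem~\ref{thm:ssrp}, and with it Theorem~\ref{thm:sdo}.

\section{Algorithm to build DO(1)}\label{sec:do}

This section proves Theorem~\ref{thm:do}. First, $n$ searches give all distances.

We also need a shortest path tree for each source $s$. A parent of $t$ is a neighbour $u$ that minimizes $d(s,u)+w(ut)$. For $j\in\{0,1,2\}$, let $A_j[s,u]=d(s,u)\bmod M$ if $\lfloor d(s,u)/M\rfloor\equiv j\pmod3$, and let $A_j[s,u]=\infty$ otherwise. Over the neighbours $u$ of $t$, the quotient $\lfloor d(s,u)/M\rfloor$ takes at most three consecutive values. So in the $(\min,+)$-product of $A_j$ with the weight matrix, a witness for $(s,t)$ is a best neighbour in class $j$. One of the three witnesses is a parent, and Lemma~\ref{lem:product} finds them all.

\subsection{Landmark tables}

For $h=1,2,4,\dots$, \emph{band} $h$ of a tree consists of its vertices with depth in $[h,2h)$.

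Fix $h$. In all $n$ trees, consider the downward paths from depth $\lfloor h/2\rfloor$ to depth $h-1$. There are at most $n^2$ of them, and each has at least $h/2$ vertices. The greedy algorithm hits them all with a set $X_h$ of $O((n/h)\log n)$ vertices. To run it, store at each vertex of each tree the number of paths through it that are not yet hit, and keep the sums over all trees. In each tree, choosing a vertex changes the counters of at most $h$ ancestors and clears the counters of its descendants. Each counter is cleared once, so the total time is $\TL(n^2)$.

For a source $s$ and a vertex $v$, let $x_s(v)$ be the highest vertex of $X_h$ on the tree path to $v$ with depth at least $\lfloor h/2\rfloor$, if there is one. If $v$ is in band $h$, then $x_s(v)$ exists and has depth less than $h$.

\begin{lemma}\label{lem:tables}
With $\TL(n)$ searches and $\TL(n^2)$ further time and space, we can build tables with the following property. Given $s$, $t$, a vertex $v$ in band $h$ of the tree of $s$, and $z\in\{v,e_v\}$, they return $d(x_s(v),t,z)$ in $O(1)$ time.
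\end{lemma}
\begin{proof}
We build a digraph $\Gamma_x$ for each $x\in X_h$. For each source $s$ and each $u$ of depth less than $2h$ with $x_s(u)=x\ne u$, add to $\Gamma_x$ the arc from the parent of $u$ to $u$. This adds at most $n^2$ arcs in total. Every arc $u'\to u$ of $\Gamma_x$ satisfies $d(x,u)=d(x,u')+w(u'u)$, and every vertex of $\Gamma_x$ is reached from $x$ by fewer than $2h$ arcs.

Take a breadth-first tree of $\Gamma_x$ from $x$, and let all other vertices keep their parents from the tree of $x$. The result is a shortest path tree $T'$ from $x$ in which every vertex of $\Gamma_x$ has depth less than $2h$. Apply Lemma~\ref{lem:faults} with $\Delta=\infty$ to each depth $1,\dots,2h-1$ of $T'$, and store the results by depth and target. This takes $2h|X_h|=\TL(n)$ searches.

Consider a query with $x=x_s(v)$. Then $v$ is in $\Gamma_x$, and if the edge $e_v$ belongs to $T'$, its lower end is $v$. So if $z$ lies on the path to $t$ in $T'$, the answer is stored. Otherwise the answer is $d(x,t)$.
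\end{proof}

\subsection{Chains}

Fix a source $s$. Mark one child with the largest subtree at every inner vertex. A \emph{chain} is a maximal downward path $Q=q_1,\dots,q_k$ inside one band in which each $q_{i+1}$ is the marked child of $q_i$. The chains partition $V\setminus\{s\}$, and a tree path meets $O(\log n)$ of them. Let $q_0$ be the parent of $q_1$, and let $R=T_{q_1}$.

The \emph{level} of $Q$ is the number of chains met by the tree path to $q_0$. Chains of equal level have disjoint subtrees $R$. So whenever we describe a search inside $R$ for one chain, $O(\log n)$ searches carry it out for all chains of $s$.

For $v\in R$, let $q_{p(v)}$ be the last vertex of $Q$ on the tree path to $v$. It is the least common ancestor of $v$ and $q_k$. The \emph{faults of $Q$} are the edges $e_i=q_{i-1}q_i$ and the vertices $q_i$, for $1\le i\le k$. Both $e_i$ and $q_i$ affect exactly the vertices $v\in R$ with $p(v)\ge i$. Put $b(e_i)=i$ and $b(q_i)=i+1$, so that $b(z)$ is the first index below $z$.

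Run a search with region $R$ and spine $q_0,\dots,q_k$, and call its output $F$. Define
\[
g_i=\min_{j\ge i}\big(F(q_j)+D(q_j)-2D(q_i)\big)\ \ge 0 .
\]
If $g_i$ is finite, there is a walk of length $D(q_i)+g_i$ that goes from $s$ to some $q_j$ with $j\ge i$, without touching $Q$ or $e_1$ earlier, and then climbs $Q$ to $q_i$. Continuing down the tree, we obtain for every fault $z$ of $Q$ and every $v\in R$:
\begin{equation}\label{eq:g}
d(s,v,z)\le D(v)+g_i\qquad\text{whenever } b(z)\le i\le p(v).
\end{equation}

\subsection{Paths that return to the chain below the target}

A replacement path to $t$ may join $Q$ below $q_{p(t)}$ and then leave it again. We prepare for such paths as follows. A \emph{jump to $v\in R\setminus Q$} is a pair $(i,u)$ such that $u\in R$ is a neighbour of $v$ and $p(v)<i\le p(u)$. Its \emph{cost} is $D(u)+g_i+w(uv)$.

\begin{lemma}\label{lem:seeds}
For all chains of $s$, we can compute values $\sigma(v)$, $v\in R\setminus Q$, such that
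\begin{enumerate}
\item[(a)] $\sigma(v)\ge d(s,v,z)$ for every fault $z$ of $Q$, and
\item[(b)] $\sigma(v)$ is at most the cost of every jump to $v$.
\end{enumerate}
This takes $O(\log^2n)$ searches and $\TL(Mn)$ further time.
\end{lemma}
\begin{proof}
We compute two values that both satisfy (b). The first, $\sigma_1(v)$, satisfies (a) for all $z\ne q_{p(v)}$. The second, $\sigma_2(v)$, satisfies (a) for $z=q_{p(v)}$. We then take $\sigma=\max\{\sigma_1,\sigma_2\}$. An empty minimum is $\infty$.

\medskip\noindent\emph{The first value.} Let $\eta(i)=D(q_i)+d(q_i,v)-D(v)\ge0$, and put
\[
\sigma_1(v)=D(v)+\min\{g_i+\eta(i): i>p(v),\ \eta(i)\le2M\}.
\]
For a jump $(i,u)$, the tree path from $q_i$ to $u$ shows that $D(v)+\eta(i)\le D(u)+w(uv)\le D(v)+2M$. This gives (b).

Condition (a) is clear if $z$ does not affect $v$. If $z$ affects $v$ and $z\ne q_{p(v)}$, then $z$ is a proper ancestor of $q_{p(v)}$ or is incident to one. By Lemma~\ref{lem:subtree}, a shortest $q_i$--$v$ path avoids $z$ for every $i>p(v)$. Together with \eqref{eq:g}, this gives $d(s,v,z)\le D(q_i)+g_i+d(q_i,v)=D(v)+g_i+\eta(i)$.

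By the triangle inequality, $\eta$ is nondecreasing. For each $\delta\in\{0,\dots,2M\}$, binary search finds the range of indices $i>p(v)$ with $\eta(i)\le\delta$, and Lemma~\ref{lem:lca} finds the least $g_i$ in this range. Minimizing $\delta+g_i$ over $\delta$ yields $\sigma_1(v)$ in $\TL(M)$ time.

\medskip\noindent\emph{The second value.} For each $j=1,\dots,\lceil\log k\rceil$, cut $\{1,\dots,k\}$ into consecutive blocks of size $2^j$; the last block may be shorter. Split a block $J$ into its first $2^{j-1}$ indices $J^-$ and the rest $J^+$. Put $\gamma_J=\min_{i\in J^+}g_i$, and ignore $J$ if $\gamma_J=\infty$.

We run one search for each $j$. Block $J$ gives the region $R_J=\{u\in R:p(u)\in J\}$. Its spine is the part of $Q$ indexed by $J^-$. A vertex $u$ with $p(u)\in J^+$ has the seed
\[
D(u)+\min\{g_i: i\in J^+,\ i\le p(u)\}-\gamma_J\ \ge D(u).
\]
Let $\sigma_2(v)$ be the least value of $\lambda(v)+\gamma_J$ over all $j$ for which $p(v)\in J^-$, where $J$ is the block containing $p(v)$.

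For (b), let $(i,u)$ be a jump with $g_i<\infty$. The smallest block $J$ containing $p(v)$ and $i$ has $p(v)\in J^-$ and $i\in J^+$. The edge $uv$ is an $R_J$-walk. Whether or not $u\in R_J$, its cost plus $\gamma_J$ is at most $D(u)+g_i+w(uv)$.

For (a), let $z=q_{p(v)}$ with $p(v)\in J^-$. An $R_J$-walk of finite cost from $v_0$ to $v$ avoids $z$, because $z\in R_J$ is on the spine. So it suffices to show that $d(s,v_0,z)$ is at most $\gamma_J$ plus the amount charged for starting at $v_0$. If $v_0\notin R$ or $p(v_0)<\min J$, then $z$ does not affect $v_0$. If $p(v_0)>\max J$, apply \eqref{eq:g} with an index $i\in J^+$ that attains $\gamma_J$. If $v_0\in R_J$, then $p(v_0)\in J^+$, and we apply \eqref{eq:g} with the index that defines its seed.
\end{proof}

Finally, run a search with region $R$, spine $q_0,\dots,q_k$ and the seeds of Lemma~\ref{lem:seeds}. They are valid seeds by (a). Let $B(t)$ be the output for $t\in R\setminus Q$, and put $B(t)=\infty$ for $t\in Q$. An $R$-walk of finite cost to $t\notin Q$ avoids all faults of $Q$. It starts either at a vertex outside $R$, which these faults do not affect, or at a seed satisfying (a). Hence
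\begin{equation}\label{eq:B}
d(s,t,z)\le B(t)\qquad\text{for every fault $z$ of $Q$.}
\end{equation}

\subsection{The Query Algorithm}

If $z$ does not affect $t$, we return $D(t)$. Otherwise $z$ is a fault of a unique chain $Q$, and $t\in R$. Let $x=x_s(q_1)$ be the landmark for the band of $Q$. It is a proper ancestor of $q_1$, and it equals $x_s(q_i)$ for all $1\le i\le k$. We return the right side of the following identity.

\begin{lemma}\label{lem:query}
$\displaystyle d(s,t,z)=\min\Big\{D(x)+d(x,t,z),\ \ D(t)+\min_{b(z)\le i\le p(t)}g_i,\ \ B(t)\Big\}$.
\end{lemma}
\begin{proof}
Each of the three terms is at least $d(s,t,z)$. For the first term, the reason is that the tree path to $x$ avoids $z$. For the other two, use \eqref{eq:g} and \eqref{eq:B}. Now let $P$ be a replacement path. We find a term that is at most $|P|$.

Suppose $P$ contains a vertex $q_j$ of $Q$ with $j<b(z)$. The tree path to $q_j$ avoids $z$ and passes through $x$. Substituting it for $P[s,q_j]$ shows that the first term is at most $|P|$.

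So assume that every vertex of $Q$ on $P$ has index at least $b(z)$. Then $P$ avoids $e_1$, since either $z=e_1$ or $b(z)\ge2$. Let $P'$ be the part of $P$ that starts at its last vertex outside $R$. If $P'$ misses $Q$, it is an $R$-walk, and $B(t)\le|P|$.

Otherwise let $q_j$ be the first vertex of $Q$ on $P'$, and let $q_i$ be the one with the least index. Then $b(z)\le i\le j$ and $|P[s,q_j]|\ge F(q_j)$. Hence
\[
|P[s,q_i]|\ge F(q_j)+D(q_j)-D(q_i)\ge D(q_i)+g_i .
\]
The quantity $|P[s,u]|-D(u)$ never decreases along $P$. So $|P[s,u]|\ge D(u)+g_i$ for all $u$ on $P[q_i,t]$. There are two cases.
\begin{enumerate}
\item $i\le p(t)$. Taking $u=t$ shows that the second term is at most $|P|$.
\item $i>p(t)$. Let $u$ be the last vertex of $P[q_i,t]$ with $p(u)\ge i$, and let $v$ be the next vertex. All vertices $y$ of $P[v,t]$ have $p(y)<i$. By the choice of $i$, none of them is on $Q$. So $(i,u)$ is a jump to $v$, and $P[v,t]$ is an $R$-walk. By Lemma~\ref{lem:seeds}(b),
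\[
B(t)\le\sigma(v)+|P[v,t]|\le D(u)+g_i+w(uv)+|P[v,t]|\le|P|.\qedhere
\]
\end{enumerate}
\end{proof}

\subsection{Construction time, size and query time of the DO(1)}

We store all distances, the trees, and the tables of Lemma~\ref{lem:tables} for each of the $O(\log n)$ bands. For each source we also store the chains with their levels and landmarks, the arrays $(g_i)$, and the values $B(t)$ indexed by level and target. With the structures of Lemma~\ref{lem:lca} for the trees and the arrays, the total size is $\TL(n^2)$. Each term of Lemma~\ref{lem:query} then takes $O(1)$ time to evaluate.

The construction uses $\TL(n)$ searches, which run in a constant number of rounds. It also uses three $(\min,+)$-products with witnesses and $\TL(Mn^2)$ further time. By Lemma~\ref{lem:search} with $a=1$, the total time is $O(Mn^{\omega+\eps})$. This proves Theorem~\ref{thm:do}.

\begin{thebibliography}{99}\small

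\bibitem{ADVXXZ25} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.

\bibitem{AGM97} N.~Alon, Z.~Galil, and O.~Margalit. On the exponent of the all pairs shortest path problem. \emph{J. Comput. Syst. Sci.}, 54(2), 1997.

\bibitem{AN96} N.~Alon and M.~Naor. Derandomization, witnesses for Boolean matrix multiplication and construction of perfect hash functions. \emph{Algorithmica}, 16, 1996.

\bibitem{Awe85} B.~Awerbuch. Complexity of network synchronization. \emph{J. ACM}, 32(4), 1985.

\bibitem{BF00} M.~A. Bender and M.~Farach-Colton. The LCA problem revisited. In \emph{LATIN}, 2000.

\bibitem{BK09} A.~Bernstein and D.~Karger. A nearly optimal oracle for avoiding failed vertices and edges. In \emph{STOC}, 2009.

\bibitem{BCFS21} D.~Bil\`o, S.~Cohen, T.~Friedrich, and M.~Schirneck. Near-optimal deterministic single-source distance sensitivity oracles. In \emph{ESA}, 2021. arXiv:2106.15731.

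\bibitem{CC19} S.~Chechik and S.~Cohen. Near optimal algorithms for the single source replacement paths problem. In \emph{SODA}, 2019.

\bibitem{CGLNPS20} J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. In \emph{FOCS}, 2020. arXiv:1910.08025.

\bibitem{DTCR08} C.~Demetrescu, M.~Thorup, R.~A. Chowdhury, and V.~Ramachandran. Oracles for distances avoiding a failed node or link. \emph{SIAM J. Comput.}, 37(5), 2008.

\bibitem{DG22} D.~Dey and M.~Gupta. Near optimal algorithm for fault tolerant distance oracle and single source replacement path problem. In \emph{ESA}, 2022. arXiv:2206.15016.

\bibitem{GV20} F.~Grandoni and V.~Vassilevska Williams. Faster replacement paths and distance sensitivity oracles. \emph{ACM Trans. Algorithms}, 16(1), 2020.

\bibitem{GR21} Y.~Gu and H.~Ren. Constructing a distance sensitivity oracle in $O(n^{2.5794}M)$ time. In \emph{ICALP}, 2021. arXiv:2102.08569.

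\bibitem{GJM20} M.~Gupta, R.~Jain, and N.~Modi. Multiple source replacement path problem. In \emph{PODC}, 2020.

\bibitem{GS18} M.~Gupta and A.~Singh. Generic single edge fault tolerant exact distance oracle. In \emph{ICALP}, 2018.

\bibitem{HI26} K.~Harada and T.~Izumi. A simple algorithm for the directed multiple source replacement paths problem. arXiv:2608.16615, 2026.

\bibitem{KS23} A.~Karczmarz and P.~Sankowski. Sensitivity and dynamic distance oracles via generic matrices and Frobenius form. In \emph{FOCS}, 2023.

\bibitem{King99} V.~King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. In \emph{FOCS}, 1999.

\bibitem{NV26} J.~Nogler and V.~Vassilevska Williams. Undirected replacement paths: Dual fault reduces to single source. arXiv:2605.02114, 2026.

\bibitem{OpenAI26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

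\bibitem{SXY26} B.~Saha, Y.~Xu, and C.~Ye. Almost optimal multiple source shortest paths and reachability. arXiv:2606.26554, 2026.

\bibitem{SZ99} A.~Shoshan and U.~Zwick. All pairs shortest paths in undirected graphs with integer weights. In \emph{FOCS}, 1999.

\bibitem{ST83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\bibitem{Sub26} \emph{Subquadratic time matrix multiplication data structures beyond the dual exponent, with applications.} Preprint, arXiv:2612.46974.

\bibitem{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem{Zwi02} U.~Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. \emph{J. ACM}, 49(3), 2002.

\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:lower}}\label{app:lower}

Let $k=\lceil\sqrt n\rceil$, and let $A$ and $B$ be Boolean matrices of sizes $k\times n$ and $n\times n$. Take a path $s=a_1,\dots,a_{k+1}$. For each $i\le k$, attach to $a_i$ a new path with $2(k-i)+1$ edges, and call its far end $r_i$. Add vertices $y_1,\dots,y_n$ and $t_1,\dots,t_n$. Join $r_i$ to $y_j$ if $A_{ij}=1$, and join $y_j$ to $t_l$ if $B_{jl}=1$. The graph has $O(n)$ vertices. We discard those that $s$ cannot reach; a discarded $t_l$ corresponds to a zero column of $AB$.

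Suppose the edge $a_ia_{i+1}$ fails. The first vertex among $r_1,\dots,r_k$ on a path from $s$ to $t_l$ is some $r_{i'}$ with $i'\le i$. The path reaches it after $2k-i'$ edges, and needs at least two more edges to reach $t_l$. So $d(s,t_l,a_ia_{i+1})=2k-i+2$ if and only if $r_i$ and $t_l$ have a common neighbour. This happens exactly when $(AB)_{il}=1$. Hence $kn$ queries determine $AB$.\qed

\end{document}
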